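# Asymptotic completeness fails for three quasi-particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asymptotic completeness for three or more quantum particles with non-quadratic dispersion relations is a long-standing open problem. We show that it is false in general. In every dimension, it fails for three particles with a common smooth dispersion relation, equal to $|p|^2$ outside a small ball, and arbitrarily small Schwartz pair potentials. For impenetrable particles on $\mathbb Z$, it fails on a nonempty open set of finite-range dispersion relations. The mechanism is negative refraction at the collision planes, which lets one particle bounce forever between two receding ones.

## 1. The problem and the results

On $L^2(\mathbb R^{3d})$ or $\ell^2(\mathbb Z^3)$, consider

$$H=H_0+V_{12}+V_{13}+V_{23},\qquad H_0=\omega_1(p_1)+\omega_2(p_2)+\omega_3(p_3),$$

with translation-invariant short-range pair interactions $V_{ij}$. Put $H_{ij}=H_0+V_{ij}$. The index $a$ runs over $\{0,12,13,23\}$.

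Let $\mathcal H_b$ be the space of $\varphi$ satisfying

$$\lim_{L\to\infty}\sup_t\big\|\mathbf 1_{\{|x_1-x_2|+|x_2-x_3|>L\}}e^{-itH}\varphi\big\|=0 .$$

It contains all three-body bound states, that is, all direct integrals of eigenvectors at fixed total momentum. A vector $\psi$ *clusters* if there are $\varphi_b\in\mathcal H_b$ and vectors $\varphi_a$ with

$$\Big\|e^{-itH}\psi-e^{-itH}\varphi_b-\sum_a e^{-itH_a}\varphi_a\Big\|\to0\qquad(t\to\infty).$$

*Asymptotic completeness* (AC), in its weakest usual form, says that clustering vectors are dense.

Call $\psi$ **exotic** if $\psi\perp\mathcal H_b$ and, along some sequence $t_j\to\infty$,

$$e^{it_jH_a}e^{-it_jH}\psi\rightharpoonup0\quad\text{weakly, for every }a.$$

An exotic vector is orthogonal to every clustering vector. So a nonzero exotic vector disproves AC.

### Previous results

For quadratic dispersion relations, AC holds for any number of particles. This is due to Enss for three particles and to Sigal–Soffer in general [1], with another proof by Graf [2]. Dereziński [3] extended it to long-range potentials decaying faster than $|x|^{-(\sqrt3-1)}$. Yafaev's counterexamples [4] use slowly decaying long-range potentials.

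For other dispersion relations, the known results are partial.

- Dereziński [5] and Gérard [6] proved Mourre estimates under structural assumptions.
- Zielinski [7] treated dispersive charge transfer models.
- Breeling and Soffer [8] proved AC at negative non-threshold energies for a three-body system with kinetic energy $p^2+|k|$.
- Soffer and Wu [9] proved AC for three quasi-particles in $\mathbb R^3$. They assume, among other things, regular thresholds and local decay estimates for the two-body subsystems.

The general problem for three or more particles is stated as open in [10], [11], and, for lattice systems, [12, §7.2]. I know of no earlier short-range counterexample.

### New results

**Theorem 1.** Let $d\ge1$ and $\delta>0$. There is a real even $\omega\in C^\infty(\mathbb R^d)$ such that $\omega-|p|^2$ is supported in $|p|<\delta$ and has $C^1$ norm less than $\delta$, with the following property.

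Every neighbourhood of $0$ in $\mathcal S(\mathbb R^d)$ contains real even functions $V_\pm$ for which

$$H=\omega(p_1)+\omega(p_2)+\omega(p_3)+V_-(x_2-x_1)+V_+(x_2-x_3)$$

has an infinite-dimensional space of exotic vectors. In these states the distribution of $x_2/t$ has no limit. Thus AC fails, and the asymptotic velocity does not exist.

This $\omega$ is affine on some small balls. The next theorem shows that failure also occurs for analytic dispersion relations, without fine tuning.

Let $\mathcal P_R$ be the space of real trigonometric polynomials of degree at most $R$. On $\ell^2(\mathbb Z^3)$, let $\Pi_{ij}=\mathbf 1_{\{x_i<x_j\}}$ and set

$$V_{ij}=-\Pi_{ij}H_0\Pi_{ij}^\perp-\Pi_{ij}^\perp H_0\Pi_{ij}\quad(ij=12,23),\qquad V_{13}=0. \tag{1}$$

For $\omega_\nu\in\mathcal P_R$, these are bounded finite-range pair interactions. They cancel the hops that would destroy the order $x_1<x_2<x_3$, so the particles are impenetrable.

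**Theorem 2.** Let $R\ge2$ and $\omega^b=(b\cos2p,\,-2\cos p,\,b\cos 2p)$. The segment $\{\omega^b:|b|\le\frac12\}$ has a convex open neighbourhood $\mathcal N\subset\mathcal P_R^3$ carrying a real-analytic function $\lambda$ with

$$\lambda(\omega^b)=\Big(\frac{1-b}{1+b}\Big)^4$$

and the following property. For every $\omega\in\mathcal N$ with $\lambda(\omega)\neq1$, the Hamiltonian with interactions (1) has an infinite-dimensional space of exotic vectors.

Thus AC fails for $\omega^b$ when $0<|b|\le\frac12$, and on an open dense subset of $\mathcal N$ of full measure. The same ordered dynamics describes three hard rods. For $\omega_1=\omega_3$ it is also, up to a constant, a three-particle sector of a finite-range gapped spin-1 chain: take two species of impenetrable particles and a large energy cost per particle.

These theorems answer the general question negatively. In particular, the two-body hypotheses of [9] cannot simply be dropped. The theorems do not decide special convex cases such as $\omega=\sqrt{p^2+m^2}$.

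### The idea

Lamacz and Schweizer [13] study a wave hitting a photonic crystal. The outgoing Bloch wave is selected by three conditions: it has the same frequency, it has the same tangential wave number, and its flux points away from the interface. The tangential *group velocity* can nevertheless change sign. Their main tool is flux conservation on large boxes.

We apply this to the collision planes $x_i=x_j$, where the tangential wave numbers are the conserved momenta. If the tangential velocity reverses at two such planes, a wave is passed between them forever. In Section 2, flux balance gives exactly reflecting potentials. In Section 3, a nonzero conserved flux forces absolutely continuous spectrum at energies where no scattering channel is open.

Two other ideas are borrowed. The reflector in Section 2 is a form of Fano resonance [14]. The cycles in Section 3 are momentum-space analogues of internal-wave attractors [15].

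## 2. Proof of Theorem 1

Write $x=(s,z)\in\mathbb R\times\mathbb R^{d-1}$, $x_\nu=(s_\nu,z_\nu)$, $e=(1,0)$, $D=-i\partial_s$ and $D_\nu=-i\partial_{s_\nu}$. If $d=1$, omit $z$.

It suffices to construct $\omega$ equal to $|p|^2$ outside some compact set. Indeed, replacing $\omega(p)$ and $V_\pm(x)$ by $\ell^2\omega(p/\ell)$ and $\ell^2V_\pm(\ell x)$ amounts to a dilation and a change of time scale. We then take $\ell$ small.

### 2.1 The dispersion relation

Put $\tau_j=(-1)^j$ and

$$(k_0,k_1,k_2,k_3)=(0,1,3,2),\qquad r_j=100^{j+1},\quad g_j=100^{j+5}\quad(0\le j\le3).$$

Extend these sequences with period 4. Let $A_j=\{k_j,k_{j+1},g_j\}$ and $N_j=A_j\cup\{r_j\}$.

For $i,j\in\mathbb Z/4$ with $\tau_i=\tau_j$, consider the sums

$$n\pm(n'-r_i),\qquad n\in N_j,\ n'\in A_i.$$

Call a sum *principal* if $i=j$ and it has the form $r_j+(n'-r_j)$ or $n'-(n'-r_j)$. Let $S_\tau$ be the set of values of the nonprincipal sums with $\tau_j=\tau$.

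**The sets $S_+$, $S_-$ and $\bigcup_jN_j$ are disjoint.** To see this, expand each sum in powers of 100. The coefficients have modulus at most 6, so the expansion is unique. In a nonprincipal sum, $r_i$ has coefficient $-1$, $1$ or $2$, and the $r$'s of the other parity have coefficient zero. This separates $S_+$ from $S_-$. The only element of $\bigcup_jN_j$ that such a sum could equal is $r_i$. That requires the minus sign and $n=n'$. Since $N_j\cap A_{j+2}=\emptyset$, the sum would then be principal.

We can therefore define numbers $E_n,c_n$ by this table.

| $n$ | $k_j$ | $r_j$ | $g_j$ | $n\in S_\tau$ |
|---|---|---|---|---|
| $E_n$ | $0$ | $0$ | $1/2$ | $1$ |
| $c_n$ | $2\tau_j$ | $\tau_j$ | $\tau_j$ | $\tau$ |

Let $N=100^9$. Choose a smooth real even $\omega$, equal to $|p|^2$ outside a compact set, whose translates $\omega_\nu(p)=\omega(p+3\nu Ne)$ satisfy, for $|\xi|\le\frac14$,

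$$\omega_1(ne+\xi)=-\xi\cdot e,\qquad \omega_2(ne+\xi)=E_n+c_n\,\xi\cdot e,\qquad \omega_3(ne+\xi)=\xi\cdot e. \tag{2}$$

For $\omega_1$ and $\omega_3$, this is required for all integers $|n|\le N$. For $\omega_2$, it is required for $n$ in the table. These conditions prescribe $\omega$ on finitely many disjoint closed balls in $\{p\cdot e>0\}$, so such an $\omega$ exists.

Conjugation by $\exp(3iN\sum_\nu\nu s_\nu)$ replaces $\omega(p_\nu)$ by $\omega_\nu(p_\nu)$ and fixes all multiplication operators. We work in this representation.

### 2.2 Exactly reflecting potentials

Fix a real even $w\in\mathcal S(\mathbb R^d)$ with $w(0)\ne0$ and Fourier support in $|\xi|\le1/100$. Set

$$\sigma(s,z)=\int_s^\infty w(s',z)^2\,ds',\qquad \zeta(z)=\int_{\mathbb R}w(s',z)^2\,ds',\qquad \sigma_\tau(x)=\sigma(\tau x),\qquad h=iw^2 .$$

Then $\tau D\sigma_\tau=h$. The function $\sigma_\tau$ tends rapidly to $0$ as $\tau s\to+\infty$, and to $\zeta$ as $\tau s\to-\infty$. Since $\sigma$ is a convolution of $w^2$ with a tempered distribution, its Fourier support lies in $|\xi|\le2/100$. The same bound holds for $\zeta$.

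Let $a_{j,k_j}=1$, $a_{j,k_{j+1}}=-\sqrt3$ and $a_{j,g_j}=2$. For small $\kappa>0$ define

$$U_\tau(x)=2\kappa\, w(x)\sum_{\substack{0\le i\le3\\ \tau_i=\tau}}\ \sum_{n\in A_i}a_{i,n}\cos\big((n-r_i)s\big),\qquad V_\tau=-\frac{U_\tau}{1+U_\tau}.$$

The $V_\tau$ are real, even and Schwartz. They tend to zero in $\mathcal S$ as $\kappa\to0$. Fix any $\kappa$ with $\|U_\pm\|_\infty<\frac12$.

**Lemma 3.** For each $j$, with $\tau=\tau_j$, there is a finite sum $u_j=\sum_{n\in N_j\cup S_\tau}u_{j,n}e^{ins}$ satisfying

$$\sum_ne^{ins}\big(E_n+(c_n-\tau)D\big)u_{j,n}+V_\tau u_j=0. \tag{3}$$

Here $u_{j,k_j}=\sigma_\tau$ and $u_{j,k_{j+1}}=\sigma_\tau/\sqrt3$, and all other coefficients are Schwartz. Every coefficient has Fourier support in $|\xi|\le3/100$.

*Proof.* Let $\phi=\sum_{n\in N_j}\phi_ne^{ins}$, where

$$\phi_{k_j}=\sigma_\tau-h,\qquad \phi_{k_{j+1}}=\frac{\sigma_\tau}{\sqrt3}+\sqrt3\,h,\qquad \phi_{g_j}=2h,\qquad\phi_{r_j}=\frac{iw}{\kappa}.$$

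Put $u_j=(1+U_\tau)\phi$, so that $V_\tau u_j=-U_\tau\phi$. Multiply out $U_\tau\phi=\sum_n q_ne^{ins}$. Each $q_n$ is Schwartz, with Fourier support in $|\xi|\le 3/100$.

Only principal sums contribute to $q_n$ for $n\in N_j$. Hence $q_n=a_{j,n}h$ for $n\in A_j$, and

$$q_{r_j}=\kappa w\big[(\sigma_\tau-h)-(\sigma_\tau+3h)+4h\big]=0 .$$

Equation (3) follows if $(E_n+(c_n-\tau)D)u_{j,n}=q_n$ for each $n$. This is checked column by column:

| $n$ | $k_j$ | $k_{j+1}$ | $g_j$ | $r_j$ | $n\in S_\tau$ |
|---|---|---|---|---|---|
| $E_n+(c_n-\tau)D$ | $\tau D$ | $-3\tau D$ | $1/2$ | $0$ | $1$ |
| $u_{j,n}$ | $\sigma_\tau$ | $\sigma_\tau/\sqrt3$ | $4h$ | $iw/\kappa$ | $q_n$ |
| $q_n$ | $h$ | $-\sqrt3h$ | $2h$ | $0$ | $q_n$ |

∎

The cancellation of $\sigma_\tau$ in $q_{r_j}$ is flux balance. The relative speeds are $1$ and $3$, and the intensities are $1$ and $1/3$.

### 2.3 Infinitely many collisions

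Particles 1 and 3 will move with velocities $-e$ and $e$. Particle 2 will move with velocity $\pm2e$. Let

$$G(t,x)=w(x_1+te)\,w(x_3-te),\qquad X_j=\exp\big(iP^j\cdot(s_1,s_2,s_3)\big),$$

where $P^j$ has period 4 and

$$P^0=(0,0,0),\quad P^1=(0,1,-1),\quad P^2=(-2,3,-1),\quad P^3=(-2,2,0).$$

For $f\in C_c^\infty((1,\frac32))$, define $t_j=\frac56\,3^j$ and

$$F_j(t,s_2)=3^{-j/2}f\Big(\frac{2t-\tau_js_2}{3^j}\Big),\qquad \Theta_j=F_j\,G\,\zeta(z_2-z_1)\,\zeta(z_2-z_3)\,X_j\Big|_{t=t_j}.$$

Then $\|\Theta_j\|=c\|f\|_2$, with $c>0$ independent of $j$ and $f$.

**Lemma 4.** $\ \|e^{-i(t_{j+1}-t_j)H}\Theta_j-\Theta_{j+1}\|\le C_f\,3^{-j/2}$.

*Proof.* We treat even $j$. For odd $j$, exchange particles 1 and 3, use $\sigma_-$ and $V_-$, and reverse the sign of $s$ in the support estimates.

*Step 1: an exact solution.* Put

$$\Phi=G\,\zeta(z_2-z_1)\,X_j\sum_nu_{j,n}(x_2-x_3)\,e^{i(n-k_j)(s_2-s_3)}=:\sum_nY_n .$$

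The Fourier support of $Y_n$ lies in a product of balls of radius $5/100$, concentric with those in (2). After its exponential factor is removed, $H_0$ acts on $Y_n$ as $-D_1+E_n+c_nD_2+D_3$. Since $(-i\partial_t-D_1+D_3)G=0$, equation (3) gives

$$(H_{23}-i\partial_t)\Phi=0. \tag{4}$$

Write $\Phi=Y_{\rm in}+Y_{\rm out}+Z$, where $Y_{\rm in}=Y_{k_j}$ and $Y_{\rm out}=Y_{k_{j+1}}$. The exponential factor of $Y_{\rm out}$ is $X_{j+1}$.

Each term of $Z$, and also $(H_{23}-i\partial_t)Y_{\rm out}$, is bounded by $C_M|G|\langle x_2-x_3\rangle^{-M}$ for every $M$. Consequently, these functions have bounded $L^2$ norms after multiplication by any power of $\langle s_2-t\rangle$, uniformly in $t$ and $j$.

*Step 2: slowly varying envelopes.* For $F=F(t,s_2)$ smooth and compactly supported in $s_2$,

$$(H_0-i\partial_t)(FY_n)=F\,(H_0-i\partial_t)Y_n-i(\partial_tF+c_n\partial_{s_2}F)Y_n+O_{L^2}\big(\|\partial_{s_2}^2F\|_{L^2(\mathbb R)}\big). \tag{5}$$

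To prove this, let $L$ be the first-order operator whose affine symbol agrees with that of $H_0$ on the relevant product of balls in (2). Formula (5) is exact with $L$ in place of $H_0$, and $LY_n=H_0Y_n$.

Split $F=F^\flat+F^\sharp$ using a smooth Fourier cutoff that equals one near zero and is supported in $[-\frac1{100},\frac1{100}]$. Then $(H_0-L)(F^\flat Y_n)=0$. Also,

$$\|(H_0-L)(F^\sharp Y_n)\|\le C\|F^\sharp Y_n\|_{H^2}\le C\|F^\sharp\|_{H^2(\mathbb R)}\le C\|\partial_{s_2}^2F\|_{L^2(\mathbb R)}.$$

The middle inequality holds because $Y_n$ and its derivatives are bounded in $L^2$ of the remaining variables, uniformly in $s_2$ and $t$. This proves (5).

*Step 3: one collision.* On $[t_j,t_{j+1}]$, set $\widetilde F=\sqrt3F_{j+1}$ and

$$\Psi=F_j(Y_{\rm in}+Z)+\widetilde F\,Y_{\rm out}.$$

We have

$$(\partial_t+2\partial_{s_2})F_j=0,\qquad(\partial_t-2\partial_{s_2})\widetilde F=0,\qquad F_j(t,t)=\widetilde F(t,t).$$

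The first derivatives of both envelopes are uniformly $O(3^{-3j/2})$. Their second $s_2$-derivatives have $L^2$ norm $O(3^{-2j})$. By (4) and (5),

$$(H_{23}-i\partial_t)\Psi=(\widetilde F-F_j)(H_{23}-i\partial_t)Y_{\rm out}+O_{L^2}(3^{-3j/2}).$$

Since $|\widetilde F-F_j|\le C3^{-3j/2}|s_2-t|$, Step 1 shows that the whole right side is $O_{L^2}(3^{-3j/2})$.

On the supports of both envelopes, $s_2+t\ge3^j/2$. The factor $G$ decays rapidly in $s_1+t$, so $\|V_{12}\Psi\|=O(3^{-Mj})$ for every $M$. Therefore

$$\int_{t_j}^{t_{j+1}}\|(H-i\partial_t)\Psi\|\,dt\le C3^{-j/2}. \tag{6}$$

*Step 4: the endpoints.* The envelopes are supported as follows.

| time | support of $F_j$ | support of $\widetilde F$ |
|---|---|---|
| $t_j$ | $s_2-t\le-3^j/6$ | $s_2-t\ge3^j/2$ |
| $t_{j+1}$ | $s_2-t\ge3^j$ | $s_2-t\le-3^{j+1}$ |

At these times, up to errors $O_{L^2}(3^{-Mj})$, we may drop $Z$. We may also replace $\sigma(x_2-x_3)$ by $\zeta(z_2-z_3)$ where $s_2<t$, and by zero where $s_2>t$. So $\Psi(t_j)$ and $\Psi(t_{j+1})$ equal $\Theta_j$ and $\Theta_{j+1}$ up to such errors. Duhamel's formula and (6) finish the proof. ∎

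The errors in Lemma 4 are summable. Hence $\psi_f=\lim_je^{it_jH}\Theta_j$ exists and depends linearly on $f$. It satisfies

$$\|\psi_f\|=c\|f\|_2,\qquad\|e^{-it_jH}\psi_f-\Theta_j\|\to0. \tag{7}$$

### 2.4 The vectors $\psi_f$ are exotic

On the support of $\Theta_j$ we have $(-1)^js_2/t_j\in[\frac15,\frac45]$. By (7), the distribution of $x_2/t$ has no limit when $f\neq0$.

In the states $\Theta_j$, also $s_1/t_j\to-1$ and $s_3/t_j\to1$ in probability. Thus every pair distance tends to infinity in probability. In particular, $\psi_f\perp\mathcal H_b$.

Since $H_{13}=H_0$, it remains to prove

$$\langle\Theta_j,e^{-it_jH_a}\varphi\rangle\to0\qquad\text{for all }\varphi\text{ and }a=0,12,23. \tag{8}$$

Consider the self-adjoint operators

$$\begin{aligned}B_0&=p_2\cdot e,\\ B_{12}&=\omega_1(p_1)+\omega_2(p_2)+V_{12}+(p_1+p_2)\cdot e,\\ B_{23}&=\omega_2(p_2)+\omega_3(p_3)+V_{23}-(p_2+p_3)\cdot e.\end{aligned}$$

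Each $B_a$ commutes with $e^{-itH_a}$.

When $B_a$ acts on $\Theta_j$, the potential term tends to zero. As in Step 2, we may replace the dispersion relations by their affine expressions (2). After removing $X_j$, what remains is a constant $\beta_{a,j}$ plus a multiple of $D_2$, and $D_2$ acts only on $F_j$. Therefore

$$\|(B_a-\beta_{a,j})\Theta_j\|\to0,$$

where the $\beta_{a,j}$ lie in a finite set $\Sigma$.

Suppose first that $\varphi$ is orthogonal to $\ker(B_a-\beta)$ for every $\beta\in\Sigma$. For each $\eta>0$,

$$\limsup_j|\langle\Theta_j,e^{-it_jH_a}\varphi\rangle|\le C\|\mathbf 1_{\{\operatorname{dist}(B_a,\Sigma)<\eta\}}\varphi\|.$$

The right side tends to zero with $\eta$, so (8) holds.

Suppose next that $B_a\varphi=\beta\varphi$ with $\varphi\neq0$. This cannot happen for $a=0$. For $a=12$,

$$e^{-itH_{12}}\varphi=e^{-it\beta}e^{it(p_1+p_2)\cdot e}e^{-it\omega_3(p_3)}\varphi .$$

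The distribution of $x_1-x_2$ in this state is independent of $t$, whereas it escapes to infinity in $\Theta_j$. So (8) holds again. The case $a=23$ is the same.

By linearity, (8) holds for all $\varphi$. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

A hop leaving $\{x_1<x_2<x_3\}$ violates exactly one of the two inequalities, so it is cancelled exactly once by (1). Hence this sector is invariant, and $H$ acts there as the compression of $H_0$.

Use the coordinates $y=(x_2-x_1-1,\ x_3-x_2-1)\in\mathbb N_0^2$, and Fourier transform in $x_2$. The restriction of $H$ becomes $\int^\oplus T_K\,dK$. Here $T_K$ is the compression to $\ell^2(\mathbb N_0^2)$ of the finite-range convolution operator with symbol

$$\varepsilon_K(k)=\omega_1(-k_1)+\omega_2(K+k_1-k_2)+\omega_3(k_2).$$

In Sections 3.1 and 3.2, $T$ denotes the quadrant compression of any real trigonometric polynomial $\varepsilon$.

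### 3.1 Two flux lemmas

**Lemma 5 (reflection conserves flux).** Let $g$ be a real trigonometric polynomial with exactly two zeros $\alpha,\beta$ on the circle, both simple. The compression of $g(p)$ to $\mathbb N_0$ annihilates a sequence

$$e^{i\alpha n}+\gamma e^{i\beta n}+\ell(n),$$

where $\ell$ decays exponentially and $|\gamma|^2|g'(\beta)|=|g'(\alpha)|$.

*Proof.* Put $z=e^{-ik}$. Divide $g$ by $\sin\frac{k-\alpha}2\sin\frac{k-\beta}2$ and apply the Fejér–Riesz factorization to the quotient, which has constant sign. This gives

$$g=Cz^{-1}(1-ze^{i\alpha})(1-ze^{i\beta})\,q(z)\overline{q(z)}\qquad(|z|=1),$$

where the polynomial $q$ has no zeros in $|z|\le1$. Define $u$ by

$$\sum_{n\ge0}u(n)z^n=\frac1{(1-ze^{i\alpha})(1-ze^{i\beta})q(z)} .$$

Multiplying this series by the Laurent polynomial $g$ leaves only negative powers of $z$. So the compression annihilates $u$.

Partial fractions give $u(n)=Ae^{i\alpha n}+Be^{i\beta n}+O(e^{-cn})$. With $\Delta=|e^{i\alpha}-e^{i\beta}|$, we have

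$$|A|^{-1}=\Delta|q(e^{-i\alpha})|,\qquad|g'(\alpha)|=|C|\,\Delta\,|q(e^{-i\alpha})|^2,$$

and likewise at $\beta$. Thus $|A|^2|g'(\alpha)|=|B|^2|g'(\beta)|$. Divide $u$ by $A$. ∎

Let $\mu_y$ be the spectral measure of $T$ for $\delta_y$. The weight

$$m(y)=\langle y\rangle^{-5/2}+\langle y\rangle^{-3/2}\big(\langle y_1\rangle^{-2}+\langle y_2\rangle^{-2}\big)$$

is summable, so $\mu=\sum_ym(y)\mu_y$ is a finite measure. Put

$$\mathsf P(E,\eta)=\int\frac{\eta\,d\mu(s)}{(s-E)^2+\eta^2}.$$

**Lemma 6 (flux forces spectral density).** Suppose that $\eta_n\to0^+$ and $(T-E)u_n=r_n-e_n$, where

$$|r_n|\le Cm,\qquad\|u_n\|\le C\eta_n^{-1/2},\qquad\|e_n\|\le C\eta_n^{1/2},\qquad|\operatorname{Im}\langle u_n,e_n\rangle|\ge c>0 .$$

Then $\inf_n\mathsf P(E,\eta_n)>0$.

*Proof.* Drop the index $n$. For bounded Borel $g$, the triangle and Cauchy–Schwarz inequalities give

$$\|g(T)r\|\le C\sum_ym(y)\|g(T)\delta_y\|\le C\|g\|_{L^2(\mu)}.$$

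Let $Q=\mathbf 1_{[E-\eta,E+\eta]}(T)$. Let $S$ be the bounded self-adjoint operator equal to $(T-E)^{-1}$ on $\operatorname{Ran}(1-Q)$ and to zero on $\operatorname{Ran}Q$. Then $u=Qu+S(r-e)$.

Both $\langle u,(T-E)u\rangle$ and $\langle Sr,r\rangle$ are real. Therefore

$$c\le|\operatorname{Im}\langle u,e\rangle|=|\operatorname{Im}\langle u,r\rangle|\le\|u\|\,\|Qr\|+\|e\|\,\|Sr\|\le C\,\mathsf P(E,\eta)^{1/2}.\qquad∎$$

### 3.2 Cycles of reflections

A *cycle at energy $E$* is a 4-periodic sequence $k^j\in\mathbb T^2$ with $\varepsilon(k^j)=E$ and the following properties, where $v^j=\nabla\varepsilon(k^j)$.

- For even $j$, we have $v^j_1>0>v^j_2$ and $k^{j+1}_1=k^j_1$. The function $\varepsilon(k_1^j,\cdot)-E$ has exactly the two zeros $k_2^j$ and $k_2^{j+1}$.
- For odd $j$, the same holds with the coordinate indices 1 and 2 exchanged.

The four points are distinct, and the zeros just mentioned are simple. Put $q_j=|v_1^j/v_2^j|$ for even $j$, and $q_j=|v_2^j/v_1^j|$ for odd $j$. The *multiplier* of the cycle is $\lambda=q_0q_1q_2q_3$.

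**Proposition 7.** If there is a cycle at energy $E$ with $\lambda\ne1$, then $\limsup_{\eta\downarrow0}\mathsf P(E,\eta)>0$.

*Proof.* The reversed sequence $k^{1-j}$ is a cycle for $-\varepsilon$ at energy $-E$, with multiplier $1/\lambda$. So we may assume $\lambda>1$.

*Step 1: beams.* Let $\rho_0=1$ and $\rho_{j+1}=q_j\rho_j$. Then $\rho_j\asymp\lambda^{j/4}$. Define

$$\theta_j(y)=\frac{y_1}{\rho_{j+1}}+\frac{y_2}{\rho_j}\quad(j\text{ even}),\qquad\theta_j(y)=\frac{y_1}{\rho_j}+\frac{y_2}{\rho_{j+1}}\quad(j\text{ odd}).$$

Thus $v^j\cdot\nabla\theta_j=0$. Also, $\theta_j=\theta_{j+1}$ on $\{y_2=0\}$ for even $j$, and on $\{y_1=0\}$ for odd $j$.

Apply Lemma 5 to the slice of $\varepsilon-E$ through $k^j$ and $k^{j+1}$, obtaining $\gamma_j$ and $\ell_j$. Set $c_0=1$ and $c_{j+1}=\gamma_jc_j$. By that lemma, the flux

$$J=|c_j|^2\rho_j\max(v_1^j,v_2^j)>0$$

is independent of $j$. In particular, $|c_j|\asymp\rho_j^{-1/2}$.

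Fix $0\neq f\in C_c^\infty((1,\lambda))$. Define the beams and, for even $j$, the boundary layers by

$$b_j=c_jf(\theta_j)e^{ik^j\cdot y},\qquad d_j=c_jf(y_1/\rho_{j+1})\,e^{ik_1^jy_1}\,\ell_j(y_2).$$

For odd $j$, exchange the coordinate indices in $d_j$.

Let $\chi$ be real, smooth and homogeneous of degree zero on the punctured quadrant. Take it equal to one for $y_2\le y_1/2$ and to zero for $y_1\le y_2/2$. Put $\chi_j=\chi$ for even $j$ and $\chi_j=1-\chi$ for odd $j$. Finally, set

$$W_j=\chi_j(b_j+b_{j+1}+d_j),\qquad e_j=-i(v^j\cdot\nabla\chi_j)\,b_j.$$

These functions are supported in $|y|\asymp\rho_j$. They satisfy $\|W_j\|\le C\rho_j^{1/2}$ and $\|e_j\|\le C\rho_j^{-1/2}$.

*Step 2: errors.* For $j\ge j_0$, with $j_0$ large,

$$(T-E)W_j=e_j-e_{j+1}+R_j,\qquad |R_j|\le Cm,\qquad \operatorname{supp}R_j\subset\{|y|\asymp\rho_j\}. \tag{9}$$

We check this for even $j$, the odd case being symmetric. Then $W_j$ is supported far from the wall $y_1=0$. Let $L$ be the range of the convolution.

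For $y_2\ge L$, the compression has no effect. If $\varepsilon(k)=E$, Taylor's formula gives

$$(\varepsilon(p)-E)(Ae^{ik\cdot y})=\big(-i\nabla\varepsilon(k)\cdot\nabla A+O(\sup|\nabla^2A|)\big)e^{ik\cdot y}.$$

Since $v^j\cdot\nabla\theta_j=0$ and $\nabla\chi_{j+1}=-\nabla\chi_j$, the two beams contribute $e_j-e_{j+1}+O(\rho_j^{-5/2})$. The function $e^{ik_1^jy_1}\ell_j(y_2)$ solves the equation exactly in this region. So the boundary layer contributes $O(\rho_j^{-3/2}e^{-cy_2})$.

For $y_2<L$, freeze all slowly varying factors at $(y_1,0)$. This costs $O(\rho_j^{-3/2})$. The frozen function is an exact half-plane solution by Lemma 5, and $e_j$ and $e_{j+1}$ vanish here. This proves (9).

Let $u_n=\sum_{j_0\le j<n}W_j$ and $r_n=e_{j_0}+\sum_{j_0\le j<n}R_j$. Summing (9) gives $(T-E)u_n=r_n-e_n$. The supports have bounded overlap, so $|r_n|\le Cm$. Also $\|u_n\|\le C\rho_n^{1/2}$.

*Step 3: the flux.* Take $n$ large and even. On the support of $e_n$, both coordinates are comparable to $\rho_n$. There $u_n$ is the sum of $(1-\chi)b_n$, boundedly many earlier beams $b_j$, and an exponentially small term.

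An earlier beam with $j\equiv n\pmod 4$ is disjoint from $b_n$, because $\theta_{n-4l}=\lambda^l\theta_n$ and $\operatorname{supp}f\subset(1,\lambda)$. The other beams have $k^j\ne k^n$. For them, $\langle b_j,e_n\rangle$ is an oscillatory sum with $O(\rho_n^2)$ terms. Its amplitude is compactly supported in the open quadrant and has gradient $O(\rho_n^{-3})$. One summation by parts bounds it by $O(\rho_n^{-1})$.

For the main term, replace the sum by an integral and use the divergence theorem:

$$\begin{aligned}\langle(1-\chi)b_n,e_n\rangle&=\frac i2|c_n|^2\Big(\int_{\mathbb R_+^2}v^n\cdot\nabla\big[(1-\chi)^2|f(\theta_n)|^2\big]\,dy+O(1)\Big)\\&=-\frac i2|c_n|^2v_1^n\rho_n\|f\|_2^2+O(\rho_n^{-1}).\end{aligned}$$

Thus $|\operatorname{Im}\langle u_n,e_n\rangle|\to J\|f\|_2^2/2>0$. Apply Lemma 6 with $\eta_n=1/\rho_n$. ∎

### 3.3 Existence and stability of cycles

For $\omega=\omega^b$ and $K=\pi/2$, write $k=(\frac\pi4+a_1,\frac\pi4+a_2)$. Then

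$$\varepsilon_K=2\sin(a_1-a_2)-b\sin2a_1-b\sin2a_2 .$$

Consider the points $a=(0,0),(0,\pi),(\pi,\pi),(\pi,0)$, in this order. The relevant slices have the form $-2\sin a_i\,(b\cos a_i\pm1)$, so each has exactly two simple zeros. The velocities are

$$v^0=v^2=(2-2b,\,-2-2b),\qquad v^1=v^3=(-2-2b,\,2-2b).$$

So these points form a cycle at energy zero, with multiplier $\big(\frac{1-b}{1+b}\big)^4$.

A general cycle has the form $(\alpha,\beta),(\alpha,\beta'),(\alpha',\beta'),(\alpha',\beta)$. The four equations $\varepsilon_K(k^j)=E$ have linearization

$$\begin{aligned}v_1^0\dot\alpha+v_2^0\dot\beta&=\dot E,& v_1^1\dot\alpha+v_2^1\dot\beta'&=\dot E,\\ v_1^2\dot\alpha'+v_2^2\dot\beta'&=\dot E,& v_1^3\dot\alpha'+v_2^3\dot\beta&=\dot E.\end{aligned}\tag{10}$$

We apply the implicit function theorem twice. The sign conditions and the condition of exactly two simple zeros persist under small perturbations.

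First, fix $\alpha=\pi/4$ and $K=\pi/2$. Suppose $\dot\alpha=0$ and $\dot E>0$ in (10). The first two equations give $\dot\beta<0<\dot\beta'$. The third then gives $\dot\alpha'>0$ and the fourth gives $\dot\alpha'<0$, a contradiction. So $\dot\alpha=0$ forces $\dot E=0$, and then all variations vanish.

The cycle above is the same at every point of the compact segment $\{\omega^b\}$. It therefore continues analytically to a convex neighbourhood $\mathcal N$ of the segment, with energy $E(\omega)$ and multiplier $\lambda(\omega)$. This defines the function $\lambda$ of Theorem 2.

For $\omega^b$, the inequality $|\sum_\nu\omega_\nu(p_\nu)|\le\frac14$ implies $|2\cos p_2|\le\frac54$. Hence $|\omega_2'(p_2)|>\frac32$, while $|\omega_1'|,|\omega_3'|\le1$. Shrink $\mathcal N$ so that $|E(\omega)|<\frac14$ and

$$\Big|\sum_\nu\omega_\nu(p_\nu)\Big|\le\tfrac14\quad\Longrightarrow\quad|\omega_2'(p_2)|>\max\big(|\omega_1'(p_1)|,|\omega_3'(p_3)|\big). \tag{11}$$

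We also arrange that the oscillation $\max\omega_2-\min\omega_2$ exceeds those of $\omega_1$ and $\omega_3$.

Second, fix $\omega\in\mathcal N$ with $\lambda(\omega)\ne1$. If $\dot E=0$, then (10) reads

$$\dot\beta=q_0\dot\alpha,\qquad\dot\alpha=q_1\dot\beta',\qquad\dot\beta'=q_2\dot\alpha',\qquad\dot\alpha'=q_3\dot\beta .$$

Thus $\dot\alpha=\lambda\dot\alpha$, and all variations vanish. So cycles with multiplier different from one exist for all $(K,E)$ in an open rectangle $\mathcal K\times I$ around $(\pi/2,E(\omega))$, with $I\subset(-\frac14,\frac14)$.

Let $K\in\mathcal K$. If $T_K$ had no absolutely continuous spectrum in $I$, then $\mu$ would be singular there. Fatou's theorem would give $\mathsf P(E,\eta)\to0$ for almost every $E\in I$, contradicting Proposition 7. Hence the $H$-invariant space

$$\mathcal X=\int^\oplus\operatorname{Ran}\big(\mathbf 1_{(-1/4,1/4)}(T_K)\,P_{\rm ac}(T_K)\big)\,dK$$

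has nonzero fibres on a set of positive measure. It is therefore infinite-dimensional.

### 3.4 Every $\psi\in\mathcal X$ is exotic

*Bound states.* The Riemann–Lebesgue lemma in each fibre and dominated convergence give $\|\mathbf 1_{\{|y|\le L\}}e^{-itH}\psi\|\to0$ for every $L$. Thus $\psi\perp\mathcal H_b$.

*The free channel.* We claim that

$$\langle e^{-itH}\psi,e^{-itH_0}\varphi\rangle\to0\qquad\text{for all }\varphi. \tag{12}$$

The functions $\omega_2'(p_2)-\omega_1'(p_1)$ and $\omega_3'(p_3)-\omega_2'(p_2)$ are analytic and not identically zero. By linearity and density, we may assume that $\widehat\varphi$ is smooth and that each of these functions has a fixed nonzero sign on its support.

If either sign is negative, nonstationary phase shows that $e^{-itH_0}\varphi$ leaves the ordered sector. Then (12) follows.

If both signs are positive, nonstationary phase shows that $\|(H-H_0)e^{-itH_0}\varphi\|$ is integrable. By Cook's argument, $\varphi_+=\lim_{t\to\infty} e^{itH}e^{-itH_0}\varphi$ exists. Its spectral measure for $H$ is that of $\varphi$ for $H_0$. On the support of $\widehat\varphi$ we have $\omega_1'<\omega_2'<\omega_3'$, so (11) shows that this measure gives no mass to $(-\frac14,\frac14)$. Hence $\langle\psi,\varphi_+\rangle=0$, which proves (12).

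*The pair channels.* We have $H_{13}=H_0$. The cases $12$ and $23$ are symmetric, so consider $H_{12}$. It commutes with $\Pi_{12}$, and $e^{-itH}\psi\in\operatorname{Ran}\Pi_{12}$. So it suffices to test against $\varphi\in\operatorname{Ran}\Pi_{12}$. We use two standard theorems.

- A Toeplitz operator on $\ell^2(\mathbb N_0)$ with bounded, real, nonconstant symbol is purely absolutely continuous (Rosenblum [16]).
- If $A$ and $B$ are self-adjoint and $A-B$ is trace class, then $e^{itB}e^{-itA}P_{\rm ac}(A)$ converges strongly as $t\to\infty$ (Kato–Rosenblum [17, Theorem XI.8]).

Fix $p_1+p_2=P$ and $p_3$. On $\operatorname{Ran}\Pi_{12}$, the fibre of $H_{12}$ is the Toeplitz operator with symbol $\omega_1(P-k)+\omega_2(k)+\omega_3(p_3)$. This symbol is nonconstant by the condition on oscillations. Moreover, the full fibres of $H_{12}$ and $H_0$ differ by a finite-rank operator.

The two theorems and dominated convergence give a vector $\varphi'$ with

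$$\|e^{-itH_{12}}\varphi-e^{-itH_0}\varphi'\|\to0.$$

By (12), $\langle e^{-itH}\psi,e^{-itH_{12}}\varphi\rangle\to0$. So $\psi$ is exotic, and Theorem 2 is proved. ∎
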